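\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathbb B}
\newcommand{\PP}{\mathbb P}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\bx}[1]{\ensuremath{\boxed{#1}}}

\title{Two new nonarithmetic complex reflection groups\\ in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct two nonarithmetic lattices in $\PU(3,1)$ generated by complex reflections. Their adjoint trace fields are $\Q(\sqrt2)$ and $\Q(\sqrt6)$. Hence they are commensurable neither with each other nor with the lattices of Deligne--Mostow and Deraux, whose field is $\Q(\sqrt3)$. They are the monodromy groups of a double integral attached to a quartic polynomial, and their quotients are described explicitly by invariant theory.
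\end{abstract}

{\footnotesize\tableofcontents}

\section*{Introduction}

Discrete groups generated by complex reflections have been classified in two of the three Hermitian geometries of constant holomorphic curvature. Shephard and Todd \cite{ST} found the finite groups, and Popov \cite{Po} found the groups acting on a Hermitian affine space. In the third geometry, that of the complex ball, no classification is in sight. There these groups have a special importance: they are the known source of nonarithmetic lattices.

Such lattices are very scarce beyond complex dimension two. The first one in dimension three was published by Deligne and Mostow in 1986, and the second by Deraux in 2020. The aim of this paper is to construct two more, with new trace fields. The proof is geometric and uses no machine computation.

\section{Notation and formulation of the problem}

\subsection{Notation}

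The ball $\B^n$ is the set of positive lines of a Hermitian form of signature $(1,n)$, and $\PU(n,1)$ is its group of holomorphic motions. A \emph{reflection} is a motion of finite order whose fixed set has complex codimension one. A \emph{lattice} is a discrete subgroup of finite covolume. Two lattices are \emph{commensurable} if they have conjugate subgroups of finite index.

We write binary forms as polynomials in an affine coordinate $t$ on $\PP^1$. Thus a nonzero form of degree $d$ has $d$ roots, some of which may lie at $\infty$. Its order at $x\in\PP^1$ is denoted by $\ord_x$, and $\ord_x0=\infty$.

\subsection{Trace fields}\label{tf}

The \emph{adjoint trace field} $k(\Gamma)$ of a lattice $\Gamma$ is generated over $\Q$ by the traces of $\Gamma$ in the adjoint representation. Equivalently, it is generated by the numbers $|\Tr g|^2$, where $g$ runs through the unitary matrices representing elements of $\Gamma$. We use two standard facts (see \cite{Vi} and \cite[\S12]{DM}).

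\begin{enumerate}
\item[a)] Commensurable lattices have the same adjoint trace field.
\item[b)] If $\Gamma$ is arithmetic and $\B^n/\Gamma$ is not compact, then $k(\Gamma)=\Q$.
\end{enumerate}

The reason for b) is that an arithmetic lattice comes from an algebraic group over $k(\Gamma)$ which is compact at all real places but one. If $k(\Gamma)\ne\Q$, this group is anisotropic and the quotient is compact.

\subsection{Main problem}

The problem is \emph{to find the nonarithmetic lattices in $\PU(n,1)$, $n\geqslant2$, up to commensurability}. By the theorems of Margulis, Corlette and Gromov--Schoen, the real and complex hyperbolic spaces are the only irreducible symmetric spaces that can have nonarithmetic lattices. The real ones have them in every dimension.

\subsection{What is already known: the case $n=2$}

The first examples are due to Mostow \cite{Mo}. More were found by Deligne and Mostow \cite{DM} and by Deraux, Parker and Paupert \cite{DPP}, whose list contains 22 commensurability classes. Deraux \cite{De18} obtained some of them from a crystallographic group in Popov's list, with linear part $K_{12}$. Here $K_d$ is the group with number $d$ in \cite{ST}.

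\subsection{What is already known: the case $n\geqslant3$}\label{known}

Among the monodromy groups of Lauricella functions, Deligne and Mostow \cite{DM} found one nonarithmetic lattice in $\PU(3,1)$, with weights $(3,3,3,3,5,7)/12$. Couwenberg, Heckman and Looijenga \cite{CHL} extended their theory to reflection arrangements. Deraux \cite{De20} proved that one of the resulting groups, attached to $K_{29}$, gives a second commensurability class. \emph{Both lattices have adjoint trace field $\Q(\sqrt3)$} \cite{De20}. As far as we know, no example has been found for $n\geqslant4$.

The recent preprint of Yu \cite{Yu} obtains a further nonarithmetic lattice from a mirror in the construction of \cite{CHL}. We have not compared that group with ours; it can be commensurable with at most one of them.

\section{Formulation of the results}

\subsection{Ingredients of the description}\label{ingr}

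Throughout, $(p_1,p_2)$ is $(4,4)$ or $(3,6)$, and
$$
\theta_j=\tfrac12-\tfrac1{p_j},\qquad \varepsilon_j=e^{2\pi i/p_j},\qquad\text{so that}\quad \theta_1+\theta_2=\tfrac12,\quad \varepsilon_1\varepsilon_2=-1.
$$

1) Let $X^\circ$ be the set of polynomials $P(t)$ of degree $4$ such that $P(0)=0$, $P(1)=1$, and $P(P-1)$ has eight distinct roots. It is the complement of a hypersurface in $\C^3$. For $P\in X^\circ$ consider the periods of
$$
y^{-3/8-\theta_1}\,(y-1)^{-3/8-\theta_2}\,\bigl(P(t)-y\bigr)^{-5/8}\;t^{\theta_1}(t-1)^{\theta_2}\;dy\,dt. \eqno\bx1
$$
After integration in $y$, this expression defines a class $\Pi(P)$ in a four-dimensional cohomology group with a Hermitian form of signature $(1,3)$. The precise definition is in Section \ref{per}. \emph{We denote by $\Gamma_{p_1,p_2}\subset\PU(3,1)$ the projective monodromy group of $\Pi$ on $X^\circ$.}

2) Let $W\subset\C^{14}$ be the variety of tuples $w=(\ell_1,\ell_2,A_1,A_2,z)$ of binary forms of degrees $1,1,3,3,1$ such that
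$$
\ell_1A_1-\ell_2A_2=z^4 .
$$
Put $F_j=\ell_jA_j$ and $\Delta_j=\{\disc A_j=0\}$. The group $G=\SL_2(\C)\times(\C^*)^3$ acts on $W$. The first factor acts by substitutions, and $(\alpha_1,\alpha_2,\gamma)$ acts by
$$
\ell_j\mapsto\alpha_j\ell_j,\qquad A_j\mapsto\gamma^4\alpha_j^{-1}A_j,\qquad z\mapsto\gamma z.
$$
Put $\chi=\gamma^{5/2}\alpha_1^{-\theta_1}\alpha_2^{-\theta_2}$. Then $\chi^{12}$ is a character of $G$. Let $W^s\subset W^{ss}$ be the sets of stable and semistable points for this character, and let
$$
X=W^s/G\subset \overline X=W^{ss}/\!\!/G .
$$

Let $W^\circ$ be the set of those $w$ for which $F_1F_2$ has eight distinct roots. For such $w$ the roots of $\ell_1,\ell_2,z$ are distinct. So the orbit of $w$ contains exactly one point with $\ell_1=t$, $\ell_2=t-1$, $z=1$. Taking $P=F_1$ at this point, we identify $W^\circ/G$ with $X^\circ$. In particular, $W^\circ$ is connected.

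\subsection{The groups: the result}

\subsubsection{Theorem {\rm(Nonarithmetic lattices)}}\label{main}
{\it The groups $\Gamma_{4,4}$ and $\Gamma_{3,6}$ are nonarithmetic lattices in $\PU(3,1)$. They are generated by reflections and are not cocompact. Their adjoint trace fields are given in Table~$1$.}

\begin{center}
\textbf{Table 1.} The lattices $\Gamma_{p_1,p_2}$\\[2mm]
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|c|}
\hline
Group & $(\theta_1,\theta_2)$ & Orders of generating reflections & Adjoint trace field\\ \hline
$\Gamma_{4,4}$ & $(1/4,\,1/4)$ & $4$ & $\Q(\sqrt2)$\\ \hline
$\Gamma_{3,6}$ & $(1/6,\,1/3)$ & $3$ and $6$ & $\Q(\sqrt6)$\\ \hline
\end{tabular}
\end{center}

\noindent{\it Proof} is completed in Section \ref{fields}. By Sections \ref{tf} and \ref{known}, the theorem has the following consequence.

\subsubsection{Corollary}
{\it The lattices $\Gamma_{4,4}$, $\Gamma_{3,6}$ and the nonarithmetic lattices of Deligne--Mostow and Deraux in $\PU(3,1)$ belong to four different commensurability classes.}

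\subsection{The quotients: the result}

\subsubsection{Theorem {\rm(Uniformization)}}\label{unif}
{\it The group $\Gamma_{p_1,p_2}$ is a lattice, and the period map extends to an isomorphism $X\simeq\B^3/\Gamma_{p_1,p_2}$. The variety $X$ is rational and noncompact, and $\overline X\setminus X$ is a single point.}

\medskip\noindent{\it Proof} occupies Sections \ref{per}--\ref{discr}.

\subsection{Further remarks}

a) The plan of the proof is that of Deligne and Mostow \cite{DM}: extend a period map to the stable points of a quotient, and prove completeness at the cusps. Their local systems have rank one. Ours is a twisted pullback of a hypergeometric system of rank two. Such pullbacks are a known source of isomonodromic families; see Doran \cite{Do}. Arithmetic ball quotients were obtained from weighted curves on surfaces by Yu and Zheng \cite{YZ}. What is new here is the family \bx1. The identity in Section \ref{jac} is in the spirit of Varchenko's formulas for determinants of periods, but is proved directly.

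b) As a check, which is not used below, we computed the orbifold Euler characteristic of $X$ by counting strata. It is $-17/144$ for $\Gamma_{4,4}$ and $-11/108$ for $\Gamma_{3,6}$. Equivariant localization gives $17/576$ and $11/432$ for the degree of the $\Q$-line bundle defined by $\chi$. The ratio is $-4$ in both cases, as Hirzebruch proportionality requires. We omit these calculations.

c) The construction gives neither a cocompact example nor an example with $n\geqslant4$.

\section{Periods}\label{per}

\subsection{The hypergeometric equation}

Consider the vector function
$$
\Phi(\xi)=\Bigl({}_2F_1\bigl(\tfrac58,\tfrac58-\theta_1;\tfrac34;\xi\bigr),\;\;
\xi^{1/4}\,{}_2F_1\bigl(\tfrac78,\tfrac78-\theta_1;\tfrac54;\xi\bigr)\Bigr).
$$
Its components form a basis of solutions of the hypergeometric equation with exponents
$$
(0,\tfrac14)\ \text{ at }0,\qquad (0,-\theta_2)\ \text{ at }1,\qquad (\tfrac58,\tfrac58-\theta_1)\ \text{ at }\infty .
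$$
The exponent differences have sum $3/4<1$. By Schwarz's classical theorem, the ratio of the components maps the upper half-plane onto a hyperbolic triangle with angles $\pi/4$, $\pi\theta_2$, $\pi\theta_1$ in a disc centered at $0$. Hence the monodromy is irreducible, it preserves a form $\langle v,v\rangle=|v_1|^2-C|v_2|^2$ with $C>0$, and $\langle\Phi,\Phi\rangle>0$.

The vertices of the triangle lie inside the disc. So the size of $\langle\Phi,\Phi\rangle$ at each singular point is governed by the smaller exponent, and
$$
\langle\Phi,\Phi\rangle\asymp|1-\xi|^{-2\theta_2}(1+|\xi|)^{-1/4}. \eqno\bx2
$$
Here $\asymp$ means that the ratio lies between two positive constants.

\subsection{The period map}\label{pm}

For $w\in W$ with $F_1F_2\neq0$ put
$$
\xi=z^4/F_1,\qquad 1-\xi=F_2/F_1,\qquad
\omega=F_1^{-5/8}\,\ell_1^{\theta_1}\ell_2^{\theta_2}\,\Phi(\xi)\,dt .
$$
The coefficient of $dt$ is homogeneous of degree $-2$. So $\omega$ is a multivalued $\C^2$-valued form on $\PP^1$, whose definition is compatible with the action of $\SL_2(\C)$. By Euler's integral formula, on $X^\circ$ it is obtained from \bx1 by integrating in $y$.

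In suitable bases of $\C^2$, the two components of $\omega$ are as follows. The letter $u$ stands for various invertible holomorphic functions of $(w,t)$.
$$
\left.
\begin{array}{lll}
\xi\text{ near }\infty:& \ell_1^{\theta_1}u\,dt, & A_1^{-\theta_1}u\,dt;\\[1mm]
\xi\text{ near }1:& \ell_2^{\theta_2}u\,dt, & A_2^{-\theta_2}u\,dt;\\[1mm]
\xi\text{ near }0:& F_1^{-5/8}\ell_1^{\theta_1}\ell_2^{\theta_2}(1+O(\xi))\,dt,\quad & zF_1^{-7/8}\ell_1^{\theta_1}\ell_2^{\theta_2}(1+O(\xi))\,dt.
\end{array}\right\}\eqno\bx3
$$
The last line shows that $\omega$ is holomorphic and unramified along $z=0$. Thus $\omega$ is a single-valued form with values in a flat Hermitian bundle $V$ of signature $(1,1)$ on $\{(w,t)\mid F_1F_2(t)\neq0\}$.

Let $w\in W^\circ$. At each of the eight roots, the local monodromy of $V$ has exactly one eigenvalue equal to $1$. Let $\iota$ be the inclusion of the punctured sphere in $\PP^1$. For $U\subset\PP^1$ write $H^m(U)=H^m(U,\iota_*V)$, and put
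$$
H_w=H^1(\PP^1).
$$
The spaces $H_w$ form a local system on $W^\circ$. The cup product gives it a flat Hermitian form, represented by $(a,b)=\frac i2\int\langle a\wedge b\rangle$.

By \bx3, near each root $\omega$ has a $V$-valued primitive that tends to zero. Therefore it defines a class $\Pi(w)\in H_w$, and $(\Pi,\Pi)$ is the convergent integral $\frac i2\int\langle\omega\wedge\omega\rangle$. By \bx2,
$$
N(w):=(\Pi(w),\Pi(w))\asymp\int_{\PP^1}|A_1|^{-2\theta_1}|A_2|^{-2\theta_2}\bigl(|F_1|+|F_2|\bigr)^{-1/4}\,|dt\wedge d\bar t\,|>0. \eqno\bx4
$$
In a flat trivialization, $\Pi$ is a multivalued holomorphic function on $W^\circ$. By \emph{monodromy} we mean the linear transformations that it undergoes. For $g\in G$ near $1$ we have $\Pi(gw)=\chi(g)^{-1}\Pi(w)$. The line $f(w)=\C\,\Pi(w)$ is the \emph{period map}; it is constant along the orbits of $G$.

\subsection{Discs without cohomology}

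\subsubsection{Lemma}\label{acyc}
{\it Let $w\in W^\circ$, and let $D$ be a disc containing exactly two roots of $F_1F_2$. Then $H^*(D)=0$ in each of the following cases.
\begin{enumerate}
\item[\rm a)] The roots belong to $\ell_j$ and $A_j$, and on $D$ the function $\xi$ is near $\infty$ if $j=1$, or near $1$ if $j=2$.
\item[\rm b)] The function $F_1/z^4$ maps a subdisc of $D$ bijectively onto a domain containing $[0,1]$.
\end{enumerate}}

\begin{proof}
The Euler characteristic of $\iota_*V$ on $D$ is $2-1-1=0$, and $H^2(D)=0$. So it suffices to show that the monodromy in $D$ fixes no nonzero vector. In case a) this is clear from \bx3. In case b) the monodromy in $D$ is, up to scalars, the whole monodromy of $\Phi$, which is irreducible.
\end{proof}

\subsection{Local monodromy}

\subsubsection{Theorem}\label{mono}
{\it Let $w_0\in W$ be a point at which exactly two of the eight roots of $F_1F_2$ coincide. Let $T$ be the monodromy along a loop in $W^\circ$ close to $w_0$.
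\begin{enumerate}
\item[\rm a)] If both roots belong to $A_j$ and the loop goes once around $\Delta_j$, then $T$ is diagonalizable with eigenvalues $\varepsilon_j,1,1,\dots,1$.
\item[\rm b)] If they do not both belong to the same $A_j$, then $T=1$.
\end{enumerate}}

\begin{proof}
Let $D$ be a small disc about the double root. Outside $D$, the roots and the bundle $V$ form a trivial family over a whole neighborhood of $w_0$. So $T$ is the identity on the image of $H^1_c(\PP^1\setminus\overline D)$. This image is the kernel of the restriction $H_w\to H^1(D)$.

a) By \bx3, on $D$ the bundle $V$ is the sum of a trivial line bundle and the line bundle $L$ defined by $A_j^{-\theta_j}$. Since $2\theta_j\notin\Z$, the space $H^1_c(D,L)=H^1(D,L)=H^1(D)$ is a line. Hence $H_w$ is the direct sum of this line and the kernel above. On the line, $T$ acts as on the period
$$
\int_{-\sqrt c}^{\sqrt c}(t^2-c)^{-\theta_j}dt=\mathrm{const}\cdot c^{1/2-\theta_j}\eqno\bx5
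$$
when $c$ goes once around $0$. This is multiplication by $\varepsilon_j$.

b) It suffices to show that $H^1(D)=0$. If the roots belong to $\ell_j$ and $A_j$, apply Lemma \ref{acyc}a). Otherwise they belong to $F_1$ and $F_2$, and they meet at the root of $z$. For a nearby $w\in W^\circ$, choose the coordinate so that $z=t$ and $F_1=(t-a)u(t)$, with $a\ne0$ small. For $t=a(1+\sigma)$ we get $F_1/z^4=a^{-3}\sigma(1+\sigma)^{-4}u$. This function is injective on a small fixed disc about $\sigma=0$, and its image contains a large disc about $0$. Apply Lemma \ref{acyc}b).
\end{proof}

\subsection{The signature}\label{sig}

We need the following facts about local systems of rank one \cite[\S\S2--3]{DM}. Let $t_1,\dots,t_4\in\PP^1$ be distinct, and let $0<\mu_i<1$ have an integer sum $s$. Let $L$ be the local system defined by $\prod(t-t_i)^{-\mu_i}$. Then $H^1(L)$ has signature $(s-1,3-s)$. The forms $Q(t)\prod(t-t_i)^{-\mu_i}dt$ with $\deg Q\leqslant s-2$ map isomorphically onto a maximal positive subspace. If $s=2$, this positive line is a nonconstant function of the cross-ratio.

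\subsubsection{Theorem}\label{sign}
{\it The space $H_w$ has dimension $4$ and signature $(1,3)$. Thus $f$ takes values in $\B^3$. The map $f$ has rank $3$ at a general point.}

\begin{proof}
Let $w_0=(\ell,\ell,A,A,0)$, where $\ell A$ has four distinct roots. Near $w_0$ the variety $W$ is smooth, with coordinates given by $F_1$, $z$ and the scalings of $\ell_1,\ell_2$. Take small discs about the four roots, and let $U$ be the complement of their closures.

For $w\in W^\circ$ near $w_0$, these discs have no cohomology. Indeed, it is enough to check this at one such $w$. If the root of $z$ lies in $U$, then Lemma \ref{acyc}b) applies. Consequently $H_w=H^1_c(U)$.

On $U$ the function $\xi$ is small. By the last line of \bx3, $V$ is there an orthogonal sum $L'\oplus L''$ of a positive and a negative line bundle. Their weights $\mu_i$ are
$$
\bigl(\tfrac58,\tfrac58,\tfrac58,\tfrac18\bigr)\quad\text{and}\quad\bigl(\tfrac78,\tfrac78,\tfrac78,\tfrac38\bigr),
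$$
with sums $2$ and $3$. So
$$
H_w=H^1(U,L')\oplus H^1(U,L''). \eqno\bx6
$$
The first summand has signature $(1,1)$. The second has signature $(0,2)$, because $L''$ is negative.

The right side of \bx6 and the class $\Pi=(\Pi',\Pi'')$ of $\omega|_U$ are defined for all $w$ near $w_0$. On $\{z=0\}$ we have $\Pi''=0$, and $\Pi'$ is proportional to the class of $A^{-5/8}\ell^{-1/8}dt$. The line spanned by this class is nonconstant. The derivative of $\Pi''$ in $z$ sends a linear form $z$ to the class of $zA^{-7/8}\ell^{-3/8}dt$. It is therefore an isomorphism onto the second summand. Hence $f$ has rank $3$ at general points of $\{z=0\}$, and so at general points of $W^\circ$.
\end{proof}

\section{Stable points}

\subsection{The numerical criterion}

For $w\in W$ and $x\in\PP^1$ put
$$
k_j=\ord_xA_j,\qquad \kappa=\min(\ord_xF_1,\ord_xF_2),\qquad E_x=\theta_1k_1+\theta_2k_2+\kappa/8 .
$$

\subsubsection{Theorem}\label{stab}
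{\it A point $w$ is semistable {\rm(}resp.\ stable{\rm)} if and only if $A_1\neq0$, $A_2\neq0$, $(\ell_1,\ell_2)\neq(0,0)$, and $E_x\leqslant1$ {\rm(}resp.\ $E_x<1${\rm)} for all $x$. The variety $\overline X$ is projective.}

\begin{proof}
We use the Hilbert--Mumford criterion in King's form \cite[Prop.\ 2.5]{Ki}. The point $w$ is semistable (resp.\ stable) if and only if $\langle\chi,\lambda\rangle\geqslant0$ (resp.\ $>0$) for every nontrivial one-parameter subgroup $\lambda$ such that $\lim_{s\to0}\lambda(s)w$ exists.

Let $\lambda$ have $\alpha_j=s^{a_j}$ and $\gamma=s^{b}$. For some $x\in\PP^1$ and $r\geqslant0$, its $\SL_2$-component acts on a nonzero form $Q$ of degree $d$ with lowest weight $(2\ord_xQ-d)r$. We have $\langle\chi,\lambda\rangle=\frac52b-\theta_1a_1-\theta_2a_2$.

If $A_j=0$, take $a_j=1$ and all other parameters zero. If $\ell_1=\ell_2=0$, take $b=-1$, $a_1=a_2=-4$, $r=0$. In both cases the limit exists and the pairing is negative.

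Now exclude these cases. The forms $A_j$ have limits if and only if
$$
m_j:=4b-a_j+(2k_j-3)r\geqslant0 .
$$
A nonzero $\ell_j$ has a limit if and only if $4b\geqslant m_j+(4-2\ord_xF_j)r$. These inequalities give $4b\geqslant(4-2\kappa)r$. Since $\ord_xz^4\geqslant\kappa$, it follows that $z$ has a limit as well. Finally,
$$
\langle\chi,\lambda\rangle=\tfrac b2+\theta_1m_1+\theta_2m_2+\bigl(\tfrac32-2\theta_1k_1-2\theta_2k_2\bigr)r\;\geqslant\;2r(1-E_x).
$$
Equality holds exactly when $m_1=m_2=0$ and $4b=(4-2\kappa)r$. For $r=0$ this means that $\lambda$ is trivial. The criterion follows.

The subgroup $\alpha_1=\alpha_2=\gamma=s$ contracts $W$ to $0$. So all $G$-invariant polynomials are constant, and $\overline X$ is projective.
\end{proof}

If $\kappa\geqslant1$, then $z(x)=0$. Hence for $1\leqslant\kappa\leqslant3$ both $F_j$ have order $\kappa$ at $x$, and $k_j\in\{\kappa-1,\kappa\}$. This gives Table 2.

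\begin{center}
\textbf{Table 2.} The values of $E_x$\\[2mm]
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|c|c|c|c|}
\hline
$\kappa$ & $(k_1,k_2)$ & $(p_1,p_2)=(4,4)$ & $(p_1,p_2)=(3,6)$\\ \hline
$0$ & $(k,0)$, $k\leqslant3$ & $k/4$ & $k/6$\\
$0$ & $(0,k)$, $k\leqslant3$ & $k/4$ & $k/3$\\
$1$ & $k_j\leqslant1$ & $\leqslant5/8$ & $\leqslant5/8$\\
$2$ & $(1,1)$ & $3/4$ & $3/4$\\
$2$ & $(2,1)$ & $1$ & $11/12$\\
$2$ & $(1,2)$ & $1$ & $13/12$\\
$2$ & $(2,2)$ & $5/4$ & $5/4$\\
$3$ & $k_j\geqslant2$ & $\geqslant11/8$ & $\geqslant11/8$\\
$4$ & some $k_j=3$ & $\geqslant5/4$ & $\geqslant1$\\ \hline
\end{tabular}
\end{center}

In the last entry, equality holds only for $(k_1,k_2)=(3,0)$, which forces $\ell_2=0$. If some $\ell_j$ vanishes identically at a semistable point, then $\kappa=4$ at the root of $z$. So \emph{$F_1F_2\neq0$ at every stable point}. Clearly $W^\circ\subset W^s$.

\subsubsection{Corollary}\label{cusp}
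{\it The set $\overline X\setminus X$ is a single point. It corresponds to the closed orbit in $W^{ss}$ of
$$
w_\infty=(\ell_1,\ell_2,A_1,A_2,z)=
\begin{cases}(1,\;t,\;t^2,\;t,\;0)&\text{for }(p_1,p_2)=(4,4),\\
(1,\;0,\;1,\;t^3,\;1)&\text{for }(p_1,p_2)=(3,6).\end{cases}
$$
The point $w_\infty$ lies in the closure of $W^\circ$.}

\begin{proof}
Let $w$ be semistable with $E_x=1$, and put $x$ at $t=0$. Take the limit under a subgroup $\lambda$ with $r>0$ and $\langle\chi,\lambda\rangle=0$. It replaces $A_j$ by its lowest term. It replaces $\ell_j$ by its lowest term if $\ord_xF_j=\kappa$, and by $0$ otherwise. It replaces $z$ by its lowest term if $\ord_xz^4=\kappa$, and by $0$ otherwise. For each pair $(p_1,p_2)$, Table 2 has two cases with $E_x=1$. Up to scaling, they give $w_\infty$ and its image under $t\mapsto1/t$. So every strictly semistable orbit has $w_\infty$ in its closure, which proves the first two assertions.

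Every point with $F_1F_2\ne0$ lies in the closure of $W^\circ$: perturb $F_1$ and $z$, and follow the roots of $\ell_1$ and $\ell_2$. In the case $(3,6)$, the point $w_\infty$ is a limit of such points, obtained by factoring $F_1=1+\ell_2t^3$ as $\ell_2\to0$.
\end{proof}

\subsection{Local structure}

\subsubsection{Theorem}\label{loc}
{\it The variety $W^s$ is normal of dimension $9$, and $W^\circ$ is dense in it. The function $\disc A_j$ vanishes to first order along $\Delta_j$. Every point of $W^s$ has a neighborhood with a finite Galois cover by a smooth germ, which in codimension one is ramified exactly along $\Delta_1$ and $\Delta_2$, with indices $p_1$ and $p_2$.}

\begin{proof}
Let $S=\C^7$ be the space of pairs $(F_1,z)$, and put $F_2=F_1-z^4$. Up to the two scalings of $\ell_1,\ell_2$, a point of $W^s$ is a point of $S$ together with a marked root of $F_1$ and a marked root of $F_2$.

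Fix $w\in W^s$, and choose $t$ so that all roots are finite. Near a root of $F_j$ of multiplicity $k\geqslant2$, a deformation of $F_j$ is a unit times a Weierstrass polynomial. After a translation of $t$, this polynomial has $k-1$ nonleading coefficients. We call them the \emph{parameters} of the root. Vary $F_1$ by $\delta F$ with $z$ fixed. Up to an invertible linear change, the differentials of the parameters are the Taylor coefficients of $\delta F$ of orders $0,\dots,k-2$ at the root.

\medskip
\textbf{Case 1: $F_1$ and $F_2$ have no common multiple root.}
If $z=0$, there are no multiple roots at all. If $z\ne0$, a root of multiplicity $k\geqslant2$ is a critical point of order $k-1$ of $F_1/z^4$. This function is a nonconstant polynomial of degree at most $4$ on $\PP^1\setminus\{z=0\}$. So there are at most three parameters in total. By Hermite interpolation they are independent functions on $S$.

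The space of centered monic polynomials of degree $k$ with a marked root is smooth. Its coordinates are the marked root and the parameters of the remaining factor of degree $k-1$. So $W$ is smooth at $w$, and the parameters of the multiple roots of $A_1$ and $A_2$ are part of a coordinate system. It remains to treat each such root separately.

For a double root of $A_j$, the divisor $\Delta_j$ is $\{c=0\}$, where $c$ is the parameter. We adjoin $c^{1/p_j}$. For a triple root, stability gives $p_j\in\{3,4\}$, and $\Delta_j$ is a cuspidal cubic in the plane of the two parameters. We use the quotient map $\C^2\to\C^2/K$, where $K=K_4$ for $p_j=3$ and $K=K_8$ for $p_j=4$. It is ramified exactly over a cuspidal cubic, with index $p_j$ \cite{OS}.

\medskip
\textbf{Case 2: $F_1$ and $F_2$ have a common multiple root $x$.}
By Table 2 it is a double root of both. It is unique. For $z\neq0$ it is the root of $z$. For $z=0$ we have $\sum_xE_x=2$, so two such roots cannot both have $E_x<1$.

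For points of $S$ near the given one, let $c_j$ be the critical value of $F_j$ near $x$. Up to a unit, $c_j$ is the parameter of this root of $F_j$. Let $\tau$ be the critical point of $F_1$ near $x$, and write $z=\zeta+z_1(t-\tau)$. Then
$$
F_2(\tau+\zeta\sigma)=c_1+\zeta^2\bigl[\sigma^2u-\zeta^2(1+z_1\sigma)^4\bigr],
$$
where $u$ is a unit. The bracket has a nondegenerate critical point $\sigma=O(\zeta^2)$, with critical value $-\zeta^2(1+O(\zeta^2))$. Hence
$$
c_1-c_2=\eta^4,\qquad\text{where }\eta=\zeta\cdot(\text{unit}).
$$

There is at most one other multiple root $x'$, and it is double. Indeed, there is none if $z=0$, and $F_1/z^4$ is a quadratic polynomial if $z\neq0$. The functions $c_1$, $\eta$ and the parameter of $x'$ are independent on $S$. To see this, first vary $F_1$ by $\delta F$ with $(\delta F)'(x)=0$ and arbitrary values at $x$ and $x'$. To first order this leaves $\eta$ fixed and moves the other two freely. Then vary $z(x)$, which moves $\eta$. So $x'$ can be treated separately, as in Case 1.

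If $k_j=1$, the marked root of $F_j$ is near $x$, and marking it means adjoining $\sqrt{c_j}$. If $k_j=2$, then $\Delta_j$ has the local branch $c_j=0$, and we adjoin $c_j^{1/p_j}$. By Table 2, either $(k_1,k_2)=(1,1)$, or $(k_1,k_2)=(2,1)$ and $p_1=3$. The result is the surface
$$
v_1^2-v_2^2=\eta^4\qquad\text{or}\qquad v_1^3-v_2^2=\eta^4 .
$$
These are the Du Val singularities $\mathsf A_3$ and $\mathsf E_6$. Each is a quotient of $\C^2$ by a finite group acting freely outside $0$. This gives the required cover. It is Galois, because a smooth germ remains simply connected after removing a subset of codimension two.

The remaining assertions are read off from these local models.
\end{proof}

\subsection{The orbifold $X$}\label{orb}

The group $G$ acts properly on $W^s$, with finite stabilizers. A point $w\in W^s$ has a three-dimensional analytic slice $\Sigma$, invariant under the stabilizer $G_w$, such that $\Sigma/G_w$ is open in $X$. Near $w$, the variety $W$ is the product of $\Sigma$ and a neighborhood of $1$ in $G$.

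The cover in Theorem \ref{loc} is therefore the product of this neighborhood and a cover $\widetilde\Sigma\to\Sigma$. The germ $\widetilde\Sigma$ is smooth, and the action of $G_w$ lifts to it, since it is the universal cover with the prescribed ramification. \emph{The maps $\widetilde\Sigma\to X$ make $X$ a connected complex orbifold.} We denote by $\widetilde\Sigma^\circ$ the preimage of $W^\circ$ in $\widetilde\Sigma$.

\section{Discreteness}\label{discr}

\subsection{Extension of the period map}

\subsubsection{Lemma}\label{bound}
{\it The function $N$ is bounded near every point of $W^s$. It tends to $\infty$ as $w$ tends to a point of the orbit $Gw_\infty$.}

\begin{proof}
Let $w\in W^s$ and $x\in\PP^1$, and choose $j$ with $\ord_xF_j=\kappa$. In \bx4, bound $(|F_1|+|F_2|)^{-1/4}$ by $|F_j|^{-1/4}$. Near $(w,x)$ the integrand is then at most a constant times $\prod|t-t_i|^{-e_i}$. Here the $t_i$ are moving roots, and $\sum e_i=2E_x<2$. By H\"older's inequality, the integral near $x$ is bounded uniformly.

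At $w_\infty$ the integrand is a constant times $|t|^{-2}$. So the second assertion follows from Fatou's lemma.
\end{proof}

\subsubsection{Proposition}\label{ext}
{\it On every chart, each branch of $f$ is single-valued and extends to a holomorphic map $\widetilde\Sigma\to\B^3$.}

\begin{proof}
The complement of $W^\circ$ in $W^s$ lies over three irreducible hypersurfaces of $S$. On them, $F_1$ has a multiple root, or $F_2$ has a multiple root, or $F_1$ and $z$ have a common root. At a general point of each, exactly two of the eight roots coincide. Theorems \ref{mono} and \ref{loc} now show that the monodromy is trivial around every divisor in $\widetilde\Sigma\setminus\widetilde\Sigma^\circ$. Such loops generate $\pi_1(\widetilde\Sigma^\circ)$, so $f$ is single-valued. It is bounded, hence it extends holomorphically. By the maximum principle the extension takes values in the open ball.
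\end{proof}

\subsection{The Jacobian}\label{jac}

\subsubsection{Theorem}\label{etale}
{\it The map $f\colon\widetilde\Sigma\to\B^3$ is a local biholomorphism.}

\begin{proof}
The five equations of $W$ have independent differentials wherever $\ell_1,\ell_2,A_1,A_2$ have no common root. In $W^s$ this excludes only a subset of codimension two, namely the points of Case 2 with $k_1=k_2=1$. Outside it, the Poincar\'e residue of the standard volume form of $\C^{14}$ is a nowhere vanishing $9$-form on $W$.

Contract this form with a basis of the Lie algebra of $G$. We obtain a $3$-form $\nu_0$ that vanishes nowhere on the smooth part of each slice. It transforms under $G$ by the character
$$
(\alpha_1\alpha_2)^2\cdot\gamma^{32}(\alpha_1\alpha_2)^{-4}\cdot\gamma^2\cdot\gamma^{-20}=\gamma^{14}(\alpha_1\alpha_2)^{-2}.
$$
The four factors come from the $\ell_j$, the $A_j$, the form $z$, and the equations. The function $\disc A_j$ transforms by $\gamma^{16}\alpha_j^{-4}$. Put
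$$
\nu=(\disc A_1)^{1/p_1-1}(\disc A_2)^{1/p_2-1}\,\nu_0 .
$$
Since $1-1/p_j=\frac12+\theta_j$, the form $\nu$ transforms by
$$
\gamma^{-10}\alpha_1^{4\theta_1}\alpha_2^{4\theta_2}=\chi^{-4}. \eqno\bx7
$$
By Theorem \ref{loc}, the pullback of $\nu$ to $\widetilde\Sigma$ is holomorphic and nonzero in codimension one, and hence everywhere.

Choose coordinates in $H_w$ in which the Hermitian form is $|v_0|^2-|v_1|^2-|v_2|^2-|v_3|^2$. Write $\Pi=h\cdot(1,f_1,f_2,f_3)$ and define $J$ by
$$
h^4\,df_1\wedge df_2\wedge df_3=J\,\nu .
$$
Up to a constant, the left side is $\det(\Pi,d\Pi,d\Pi,d\Pi)$. It transforms by $\chi^{-4}$ under $G$, and by constants of modulus one under monodromy. By \bx7, $|J|$ is therefore a single-valued function on $X^\circ$. It is not identically zero, by Theorem \ref{sign}.

On a chart we have $N=|h|^2(1-|f|^2)$. So $|h|$ is locally bounded on $\widetilde\Sigma$, by Lemma \ref{bound} and Proposition \ref{ext}. The function $\log|J|$ is plurisubharmonic on $\widetilde\Sigma^\circ$ and locally bounded above on $\widetilde\Sigma$. Hence it extends to a plurisubharmonic function on $X$.

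The variety $X$ is obtained from an irreducible projective threefold by deleting one point. So any two of its points lie on a compact irreducible curve in $X$. By the maximum principle, $|J|$ is a constant, and this constant is nonzero. Thus the Jacobian of $f$ with respect to $\nu$ has modulus $|J|\,|h|^{-4}$, which is locally bounded away from zero.
\end{proof}

The branches of $f$ differ by elements of $\PU(3,1)$. So Theorem \ref{etale} makes $X$ a complex hyperbolic orbifold with developing map $f$.

\subsection{Completeness}

\subsubsection{Theorem}\label{compl}
{\it The complex hyperbolic metric of $X$ is complete.}

\begin{proof}
First we construct a linear functional $\varphi$ on $H_w$ for $w\in W^\circ$ near $w_\infty$. Consider a thin annulus about the circle $|t|=1$.

In the case $(4,4)$, the function $\xi$ is small on the annulus. The first component in the last line of \bx3 is close to $t^{-5/4}t^{1/4}dt=dt/t$. In the case $(3,6)$, the function $\xi$ is close to $1$ on the annulus. The component $A_2^{-1/3}u\,dt$ in the second line of \bx3 is close to a nonzero multiple of $dt/t$. It remains holomorphic if the root of $\ell_2$ enters the annulus.

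In both cases, taking this component is a flat map $\iota_*V\to\C$ over the annulus. We normalize it by the Hermitian form of $V$; it is then unique up to a factor of modulus one. Integration along the circle gives a flat functional $\varphi$ on $H_w$, and $|\varphi(\Pi)|$ is close to a nonzero constant. In particular $\varphi\ne0$.

The functional $\varphi$ is isotropic, because the circle can be moved off itself in the annulus. A nonzero isotropic functional does not vanish on positive vectors. Hence \emph{$|\varphi(v)|^2/(v,v)$ is bounded away from zero on compact subsets of $\B^3$}.

The same construction works near every point of $Gw_\infty$. Up to a factor of modulus one, $\varphi$ does not depend on the choice of a circle separating the two points that correspond to $t=0,\infty$.

Suppose that $X$ is not complete. Then some path of finite length leaves every compact subset of $X$. We may assume that it lies in $X^\circ$. In $\overline X$ it converges to the point of Corollary \ref{cusp}.

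By the Kempf--Ness theorem \cite[\S6]{Ki}, $\overline X$ is the quotient of a level set $M\subset W^{ss}$ of the moment map by a maximal compact subgroup of $G$. The orbits meeting $M$ are exactly the closed orbits in $W^{ss}$. The set $M$ is compact, because $(\C^*)^3$ contains a subgroup with positive weights on $\C^{14}$. Lift the path to $M$. The lift approaches the compact set $M\cap Gw_\infty$.

Along a final segment of the lift, we can therefore choose $\varphi$ to be parallel. On this segment $|\varphi(\Pi)|$ is bounded, while $N\to\infty$ by Lemma \ref{bound}. So $|\varphi(\Pi)|^2/(\Pi,\Pi)\to0$, and the developed path leaves every compact subset of $\B^3$. This is impossible, since it has finite length.
\end{proof}

\subsection{Proof of Theorem \ref{unif}}

A complete connected orbifold modeled on $\B^3$ is the quotient of $\B^3$ by its holonomy group, and this group is discrete \cite[\S13.3]{Ra}. The group $\pi_1(X^\circ)$ maps onto the orbifold fundamental group of $X$. So the holonomy group is $\Gamma_{p_1,p_2}$, and $X\simeq\B^3/\Gamma_{p_1,p_2}$.

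Compactify $X^\circ$ by a divisor with normal crossings, and cover it by finitely many relatively compact punctured polydiscs. By the Schwarz lemma, on each of them the metric induced by $f$ is bounded by a multiple of the Poincar\'e metric. Hence $X$ has finite volume, and $\Gamma_{p_1,p_2}$ is a lattice.

The variety $X$ is rational, because $X^\circ$ is open in $\C^3$. The remaining assertions follow from Corollary \ref{cusp}. \qed

\section{The fields of definition}\label{fields}

\subsection{An upper bound}

\subsubsection{Proposition}\label{upper}
{\it The monodromy of $H$ on $X^\circ$ is defined over $\mathcal E=\Q(\varepsilon_1,\sqrt{-2})$. Consequently $k(\Gamma_{4,4})\subset\Q(\sqrt2)$ and $k(\Gamma_{3,6})\subset\Q(\sqrt6)$.}

\begin{proof}
On $X^\circ$ we have $\omega=t^{\theta_1}(t-1)^{\theta_2}\Psi(P(t))\,dt$, where $\Psi(y)=y^{-5/8}\Phi(1/y)$. The monodromy of $\Psi$ is generated by the matrices $g_1,g_2$ of loops about $y=0$ and $y=1$. The matrix $g_j$ has eigenvalues $1$ and $e^{-2\pi i\theta_j}=-\varepsilon_j$. The exponents of $\Psi$ at $\infty$ are $5/8$ and $7/8$, so $\Tr g_1g_2=i\sqrt2$. By irreducibility, in a suitable basis
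$$
g_1=\begin{pmatrix}-\varepsilon_1&1\\0&1\end{pmatrix},\qquad
g_2=\begin{pmatrix}1&0\\c&-\varepsilon_2\end{pmatrix},\qquad c=i\sqrt2+\varepsilon_1+\varepsilon_2\in\mathcal E .
$$
The monodromy of $t^{\theta_1}(t-1)^{\theta_2}$ also lies in $\mathcal E$. So $V$, and with it $H$, is defined over $\mathcal E$. Hence $|\Tr g|^2\in\mathcal E\cap\R$ for every monodromy matrix $g$. The field $\mathcal E$ is $\Q(\sqrt{-1},\sqrt{-2})$ or $\Q(\sqrt{-3},\sqrt{-2})$, and its real subfield is $\Q(\sqrt2)$ or $\Q(\sqrt6)$, respectively.
\end{proof}

\subsection{An irrational trace}

\subsubsection{Proposition}\label{lower}
{\it There is a monodromy matrix $g$ with $|\Tr g|^2=18+8\sqrt2$ in the case $(4,4)$, and one with $|\Tr g|^2=15+4\sqrt6$ in the case $(3,6)$.}

\begin{proof}
For small $c$ and $\eta$, consider the point of $W$ given by
$$
F_1=(t^2-c)(1-t^2),\qquad z=\eta,\qquad \ell_1=t-1,\qquad \ell_2=t-v,
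$$
where $v$ is the root of $F_2=F_1-\eta^4$ near $1$. Fix a small $r>0$, and then a much smaller $\eta\neq0$. In the disc $|c|\leqslant r$ this point lies in $W^\circ$ except for $c=0$ and $c=-\eta^4$. There it crosses $\Delta_1$ and $\Delta_2$ transversally.

Let $R_1$ and $R_2$ be the monodromies around these two values, chosen so that their product is the monodromy along $|c|=r$. By Theorem \ref{mono},
$$
R_j=1+(\varepsilon_j-1)Q_j,
$$
where $Q_j$ is a projection of rank one.

Along $|c|=r$ the decomposition \bx6 applies, and it persists as $\eta\to0$. At $\eta=0$ the loop interchanges the roots $\pm\sqrt c$, which have weight $5/8$ in $L'$ and $7/8$ in $L''$. As in \bx5, the eigenvalues are $1,\,e^{2\pi i(1/2-5/8)}$ on the first summand and $1,\,e^{2\pi i(1/2-7/8)}$ on the second. Hence
$$
\Tr R_1R_2=2-i\sqrt2 .
$$

Put $s=\sin(2\pi/p_1)$ and $x=\Tr Q_1Q_2$. Since $\varepsilon_2=-\bar\varepsilon_1$, we have $\varepsilon_1+\varepsilon_2=2is$ and $(\varepsilon_1-1)(\varepsilon_2-1)=-2is$. Therefore $\Tr R_1R_2=2+2is(1-x)$, which gives $2sx=2s+\sqrt2$. It follows that
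$$
\Tr R_1^{-1}R_2=2+(1-\bar\varepsilon_1^{\,2})x=2+i\bar\varepsilon_1(2s+\sqrt2),
$$
$$
|\Tr R_1^{-1}R_2|^2=4+4s(2s+\sqrt2)+(2s+\sqrt2)^2=6+12s^2+8\sqrt2\,s .
$$
For $p_1=4$ we have $s=1$, and for $p_1=3$ we have $s=\sqrt3/2$. These give the stated values.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

By Theorem \ref{unif}, the group $\Gamma_{p_1,p_2}$ is a lattice and is not cocompact. Propositions \ref{upper} and \ref{lower} give the fields in Table 1. They are different from $\Q$, so both lattices are nonarithmetic by Section \ref{tf}b).

The group $\pi_1(X^\circ)$ is generated by loops around the components of the hypersurface $\C^3\setminus X^\circ$. At a general point of each component, exactly two of the eight roots coincide. By Theorem \ref{mono}, each such loop acts trivially or has order $p_j$. In the latter case it acts on a chart $\widetilde\Sigma$ as a reflection, and hence on $\B^3$ as a reflection, by Theorem \ref{etale}. So $\Gamma_{p_1,p_2}$ is generated by reflections of orders $p_1$ and $p_2$. \qed

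\begin{thebibliography}{99}
\bibitem{CHL} W. Couwenberg, G. Heckman, E. Looijenga, \emph{Geometric structures on the complement of a projective arrangement}, Publ. Math. IH\'ES \textbf{101} (2005), 69--161.
\bibitem{DM} P. Deligne, G. D. Mostow, \emph{Monodromy of hypergeometric functions and non-lattice integral monodromy}, Publ. Math. IH\'ES \textbf{63} (1986), 5--89.
\bibitem{De18} M. Deraux, \emph{Non-arithmetic ball quotients from a configuration of elliptic curves in an Abelian surface}, Comment. Math. Helv. \textbf{93} (2018), 533--554.
\bibitem{De20} M. Deraux, \emph{A new non-arithmetic lattice in $\PU(3,1)$}, Algebr. Geom. Topol. \textbf{20} (2020), 925--963.
\bibitem{DPP} M. Deraux, J. R. Parker, J. Paupert, \emph{New non-arithmetic complex hyperbolic lattices}, Invent. Math. \textbf{203} (2016), 681--771; II, Michigan Math. J. \textbf{70} (2021).
\bibitem{Do} C. F. Doran, \emph{Algebraic and geometric isomonodromic deformations}, J. Differential Geom. \textbf{59} (2001), 33--85.
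\bibitem{Ki} A. D. King, \emph{Moduli of representations of finite dimensional algebras}, Quart. J. Math. Oxford \textbf{45} (1994), 515--530.
\bibitem{Mo} G. D. Mostow, \emph{On a remarkable class of polyhedra in complex hyperbolic space}, Pacific J. Math. \textbf{86} (1980), 171--276.
\bibitem{OS} P. Orlik, L. Solomon, \emph{Discriminants in the invariant theory of reflection groups}, Nagoya Math. J. \textbf{109} (1988), 23--45.
\bibitem{Po} V. L. Popov, \emph{Discrete complex reflection groups}, Commun. Math. \textbf{30} (2022), no. 3; arXiv:2304.08941.
\bibitem{Ra} J. G. Ratcliffe, \emph{Foundations of Hyperbolic Manifolds}, 2nd ed., Springer, 2006.
\bibitem{ST} G. C. Shephard, J. A. Todd, \emph{Finite unitary reflection groups}, Canad. J. Math. \textbf{6} (1954), 274--304.
\bibitem{Vi} E. B. Vinberg, \emph{Rings of definition of dense subgroups of semisimple linear groups}, Math. USSR-Izv. \textbf{5} (1971), 45--55.
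\bibitem{Yu} C. Yu, \emph{A nonarithmetic lattice from a mirror in the Couwenberg--Heckman--Looijenga construction}, arXiv:2611.00270.
\bibitem{YZ} C. Yu, Z. Zheng, \emph{Calabi--Yau varieties via cyclic covers, and complex hyperbolic structures for their moduli spaces}, preprint, 2021.
\end{thebibliography}

\end{document}
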